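\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{propn}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\lm}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\VE}{\varepsilon}

\begin{document}
\title[Distance graphs at all large scales]{The distance graphs that occur at all large scales in sets of positive upper density in $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

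\begin{abstract}
We determine, in every dimension $d\geq2$, exactly which distance graphs have all of their large dilates in every subset of $\R^d$ of positive upper density. The main ingredient is a necessary and sufficient condition for a multilinear average along real analytic curves to be controlled by a Gowers norm.
\end{abstract}
\maketitle
\setlength{\parskip}{4pt}

\section{Introduction}

\subsection{Background}

All sets below are measurable. The \emph{upper Banach density} of $A\subseteq\R^d$ is
\[\delta^*(A)=\lim_{N\to\infty}\,\sup_{y\in\R^d}N^{-d}\,|A\cap(y+[0,N]^d)|.\]
Furstenberg, Katznelson and Weiss \cite{FKW}, and Falconer and Marstrand \cite{FM}, showed that a planar set with $\delta^*(A)>0$ determines every large distance. Bourgain \cite{B} extended this to non-degenerate $k$-simplices in $\R^{k+1}$. He also saw that it fails in every dimension for three collinear points with spacing $\lm$. These satisfy $|z_1|^2-2|z_2|^2+|z_3|^2=2\lm^2$, so the union of annuli on which $|z|^2$ is close to an integer misses an unbounded set of scales. Graham \cite{Gr} extended the example to every configuration that does not lie on a sphere.

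A \emph{distance graph} $\Gamma$ is a finite connected graph whose vertices $v_1,\dots,v_n$, with $n\geq2$, are points of a Euclidean space. An \emph{isometric copy} of $\lm\cdot\Gamma$ is a tuple of distinct points $z_1,\dots,z_n$ with $|z_i-z_j|=\lm|v_i-v_j|$ for every edge $v_iv_j$.

\begin{thm}[Lyall and Magyar \cite{LM}]\label{LM}
Suppose that the vertices of $\Gamma$ can be ordered so that each has at most $k$ earlier neighbors and forms an affinely independent set with them. Let $d\geq k+1$. Then:
\begin{itemize}
\item[(i)] Every $A\subseteq\R^d$ with $\delta^*(A)>0$ contains an isometric copy of $\lm\cdot\Gamma$ for all sufficiently large $\lm$.
\item[(ii)] For each $\alpha>0$ there is $c>0$ such that every $A\subseteq[0,1]^d$ with $|A|\geq\alpha$ contains an isometric copy of $\lm\cdot\Gamma$ for all $\lm$ in some interval of length $c$.
\end{itemize}
\end{thm}

Results of this kind have also been obtained for products of simplices \cite{LM2}, for anisotropic dilations \cite{K}, and for hypercube graphs in the plane \cite{KP}. Their proofs rely on part of the configuration being free to rotate while the rest is fixed, or on a product structure. Arbitrary configurations do appear if $A$ is replaced by a small neighborhood of itself \cite{Z}, or if its density is close to $1$, see \cite{KS}.

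\subsection{Main Results}

We show that identities like the one used by Bourgain are the only obstruction, for every distance graph and in every dimension. Let $S_\Gamma\subseteq(\R^d)^n$ be the set of isometric copies of $\Gamma$.

\begin{thm}\label{main}
Let $\Gamma$ be any distance graph and $d\geq2$. Each of the conclusions \textup{(i)} and \textup{(ii)} of Theorem \ref{LM} is equivalent to the following condition.
\begin{itemize}
\item[(iii)] $S_\Gamma$ is not contained in a finite union of hypersurfaces of the form
\begin{equation}\label{hyp}
c_1|z_1|^{2m}+\dots+c_n|z_n|^{2m}=1,\qquad m\in\{1,2,\dots\},\quad c_j\in\R.
\end{equation}
\end{itemize}
The same holds with $S_\Gamma$ replaced by any semialgebraic set of $n$-tuples of distinct points that is invariant under translations and rotations.
\end{thm}

Unlike the argument in \cite{LM}, ours gives no explicit value for the constant $c$ in (ii).

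\noindent\underline{\bf Examples}

If all translates of a connected analytic family of copies lie in finitely many hypersurfaces (\ref{hyp}), then they lie in one of them. Expanding in the translation variable then shows that $\sum c_j=0$ and $\sum c_jz_j=0$ throughout the family.

\begin{enumerate}
\item[1.] Condition (iii) therefore holds if $\Gamma$ can be flexed analytically so that no fixed affine dependence persists. This is the situation in Theorem \ref{LM}. It also occurs for non-degenerate triangles in the plane glued at vertices in a tree-like manner, where Theorem \ref{LM} needs $d\geq3$.
\item[2.] Condition (iii) holds if some copy lies on a sphere, as we see by moving the center to the origin. For complete graphs this is also necessary, by Graham's example.
\item[3.] Flexible graphs can fail. Take a complete bipartite graph in $\R^3$ with classes of sizes $5$ and $4$, each affinely spanning, the first not on a sphere. It has $20<3\cdot9-6$ edges, so it is generically flexible. Choose $c_i$ on the first class with $\sum c_i=0$, $\sum c_iv_i=0$ and $\sum c_i|v_i|^2=1$. A copy $(z_i),(w_k)$ in $\R^3$ has $\sum_ic_i|z_i-w_k|^2=1$ for each $k$. The $w_k$ span affinely, since the edge lengths determine the rank three matrix $(z_i-z_1)\cdot(w_k-w_1)$. Hence $\sum c_i|z_i|^2=1$ and (iii) fails.
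\end{enumerate}

Theorem \ref{main} follows from results in which rotations play no role. Let $d\geq1$, $n\geq2$, and let $\gamma_1,\dots,\gamma_n$ be curves in $\R^d$, real analytic in a neighborhood of $[0,1]$. We call $\gamma=(\gamma_1,\dots,\gamma_n)$ \emph{non-resonant} if for every non-zero $\xi\in\C^d$ the functions $e^{\xi\cdot\gamma_1(t)},\dots,e^{\xi\cdot\gamma_n(t)}$ are linearly independent. This implies that for $i\neq j$ the curve $\gamma_i'-\gamma_j'$ lies in no proper subspace.

\begin{thm}\label{curves}
Let $\gamma$ be non-resonant. Each of the conclusions \textup{(i)} and \textup{(ii)}, with the configurations $(x+\lm\gamma_1(t),\dots,x+\lm\gamma_n(t))$ in place of the copies of $\lm\cdot\Gamma$, is equivalent to the following condition.
\begin{itemize}
\item[(iii)] There are no homogeneous polynomials $\vp_j$ of a common positive degree with $\sum_j\vp_j(x+\gamma_j(t))=1$ for all $x\in\R^d$ and $t\in[0,1]$.
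\end{itemize}
\end{thm}

The heart of the paper is a generalized von-Neumann inequality for these patterns. For real $f$ put $\Delta_hf(x)=f(x)f(x+h)$, and recall the Gowers norm
\[\|f\|_{U^s}^{2^s}=\int\Delta_{h_1}\cdots\Delta_{h_s}f(x)\,dx\,dh_1\cdots dh_s.\]

\begin{thm}[Generalized von-Neumann]\label{GvN}
Let $\gamma$ be non-resonant. There is $s\geq2$, and for each $\eta>0$ there is $c>0$, with the following property. If $f_1,\dots,f_n:\R^d\to[-1,1]$, and some $f_i$ is supported in $[0,1]^d$ and has $\|f_i\|_{U^s}\leq c$, then
\[\Bigl|\int_0^1\!\!\int_{\R^d} f_1(x+\gamma_1(t))\cdots f_n(x+\gamma_n(t))\,dx\,dt\Bigr|\leq\eta.\]
\end{thm}

\noindent\emph{Remark on the sharpness of Theorem \ref{GvN}.}
Non-resonance is necessary. If $\sum c_je^{\xi\cdot\gamma_j}=0$, then the functions $f_j(x)=\exp(iN\operatorname{Re}(c_je^{\xi\cdot x}))$ have product $1$ along the pattern. For $c_j\neq0$ all Gowers norms of $f_j1_{[0,1]^d}$ tend to $0$ as $N\to\infty$, by the Riemann--Lebesgue lemma. Now take real and imaginary parts.

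We record two further consequences.

\begin{cor}\label{lp}
Let $1<p<\infty$ with $p\notin\{2,\dots,n-1\}$. Every $A\subseteq\R^2$ with $\delta^*(A)>0$ contains, for all large $\lm$, a progression $x,x+w,\dots,x+(n-1)w$ with $\|w\|_{\ell^p}=\lm$.
\end{cor}

Cook, Magyar and Pramanik \cite{CMP} proved this for $n=3$ in high dimensions. Durcik and Kova\v c \cite{DK} proved the analogue of (ii) for all $n$, again in high dimensions.

\begin{cor}\label{weak}
Let $\gamma$ be non-resonant, and suppose that all polynomial solutions of $\sum_j\vp_j(x+\gamma_j(t))=0$ are constant. Then the integral in Theorem \ref{GvN} is jointly weak$^*$ continuous on functions bounded by $1$ and supported in a fixed ball.
\end{cor}

Weak continuity for three functions goes back to Joly, M\'etivier and Rauch \cite{JMR}. Quantitative smoothing inequalities are known for three functions \cite{C1}, for four under additional hypotheses \cite{C2}, and for polynomials of distinct degrees \cite{KMPW}. Corollary \ref{weak} is only qualitative, but allows any number of analytic curves.

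\subsection{Outline}

As in \cite{LM}, we work with uniformity norms attached to a scale $L$. We first prove a version of Theorem \ref{GvN} for functions that are nilsequences on cubes of a very small side $L$, with a bound independent of their complexity (Section \ref{structured}). An arbitrary function is of this kind if $L$ is small enough. We then increase $L$ and follow the structured parts of the $f_j$, which form a martingale. The uniform bound prevents the count from jumping, and an argument modeled on It\^o's formula shows that it cannot drift either (Section \ref{ito}).

The deep results that we quote are the inverse theorem of Green, Tao and Ziegler \cite{GTZ}, the concatenation theorem of Tao and Ziegler \cite{TZ}, and the multidimensional Szemer\'edi theorem \cite{FK}. Our use of ultrapowers follows \cite{GTZ,Sz}, and our factorizations of polynomial maps follow Green and Tao \cite{GT}. Lemma \ref{PET} is the PET induction of Bergelson and Leibman \cite{BL}, run with a weight as in Frantzikinakis \cite{Fr}. Lemma \ref{wronski} is a form of Abel's elimination method from web geometry.

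\section{A Counting Function and Local Nilsequences}\label{cf}

\subsection{The counting function}
Fix a non-resonant $\gamma$ and let $\T^d=\R^d/\Z^d$.

\begin{defn}[Counting Function]
For $\lm>0$ and bounded $f_1,\dots,f_n:\T^d\to\R$ let
\[T_\lm(f_1,\dots,f_n)=\int_0^1\!\!\int_{\T^d}\prod_{j=1}^nf_j(x+\lm\gamma_j(t))\,dx\,dt.\]
\end{defn}

Clearly $|T_\lm|\leq\|f_i\|_1\prod_{j\neq i}\|f_j\|_\infty$. Subtracting one curve from all of them affects neither $T_\lm$ nor non-resonance, so we may take any one $\gamma_i$ to be zero when convenient.

\begin{defn}[$U^s(L)$-norm]
For $0<L\leq1$ and $f:\T^d\to\R$ let $f_{y,L}(x)=f(y+Lx)1_{[0,1]^d}(x)$ and
\[\|f\|_{U^s(L)}=\int_{\T^d}\|f_{y,L}\|_{U^s}\,dy.\]
\end{defn}

This is a seminorm, bounded by $\|f\|_{2^s}$. We always take $s\geq2$. If a bounded function on a fixed cube has small $U^s$-norm, then so does its restriction to any box. Indeed, the indicator of the box can be approximated by trigonometric polynomials.

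From now on we work in a countably saturated ultrapower, and usually omit stars. A hyperreal is \emph{bounded} if its size is at most a standard number, and $a\approx b$ means that $a-b$ is infinitesimal. The torus carries its Loeb measure. Every bounded Loeb measurable function is almost everywhere the standard part of a bounded internal one, and we apply $T_\lm$ and $\|\cdot\|_{U^s(L)}$ to such functions by taking standard parts. Scales and the coefficients of polynomials are hyperreal. Degrees, Lie groups, their subgroups and lattices, and continuous functions on nilmanifolds are standard.

\subsection{Local nilsequences}
Our nilpotent Lie groups $G$ and their subgroups (other than lattices) are connected and simply connected. A lattice $\Lambda\leq G$ gives the Lie algebra $\fg$ a rational structure, and coordinates are always taken in a rational basis. A map $g$ into $G$ is \emph{polynomial} if $\log g$ is, and its degree and coefficients are those of $\log g$. A \emph{nilsequence} is a function $w\mapsto F(g(w)\Lambda)$, where $F:G/\Lambda\to\R$ is continuous and $g$ is polynomial of degree at most $D$. We call $(G,\Lambda,F,D)$ its \emph{type}. After multiplying $g$ on the right by a lattice element, we can write it as $F(b\,g(w)\Lambda)$ with $g(0)=1$ and $b$ in a fixed compact set.

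\begin{defn}
For $0<L\leq1$ let $\cN(L)$ consist of the internal $f:\T^d\to\R$ with the following property. For each standard $K$ there is a standard type such that, for every $y$, the function $f(y+Lw)$ agrees on $|w|\leq K$ with a nilsequence of that type. Let $\cZ(L)$ be the $\sigma$-algebra generated by the standard parts of these functions and the null sets.
\end{defn}

The class $\cN(L)$ is a translation invariant algebra, closed under composition with continuous functions. So any $\cZ(L)$-measurable function with values in $[-1,1]$ is an $L^2$-limit of members of $\cN(L)$ with values in $[-1,1]$. The $\sigma$-algebras $\cZ(L)$ decrease as $L$ increases, and
\begin{equation}\label{same}
\cZ(L)=\cZ(L')\quad\text{if $L/L'$ and $L'/L$ are bounded.}
\end{equation}
We write $f\perp\cZ$ if $\E(f|\cZ)=0$. Approximating by members of $\cN(L)$ and integrating in $x$ for each fixed $t$, we find that
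\begin{equation}\label{linear}
T_1(f_1,\dots,f_n)=0\quad\text{if $f_i\perp\cZ(L)$ and all other $f_j$ are $\cZ(L)$-measurable.}
\end{equation}

\begin{lem}\label{inverse}
If $f$ is bounded and $f\perp\cZ(L)$, then $\|f\|_{U^s(L)}=0$.
\end{lem}

\begin{proof}
The inverse theorem \cite{GTZ} provides, for given $s$ and $\eta$, constants $c,C>0$ and finitely many nilmanifolds with the following property. A function on $\{1,\dots,N\}$ that is bounded by $1$ and has normalized $U^s$-norm at least $\eta$ has correlation at least $c$ with some $F(a^mz)$, where $F$ is $1$-bounded and $C$-Lipschitz on one of these nilmanifolds. By Arzel\`a--Ascoli, $F$ too may be taken from a finite list.

We claim that, likewise, any $f:[0,1]^d\to[-1,1]$ with $\|f\|_{U^s}\geq\eta$ correlates with a nilsequence whose type lies in a finite list. We may assume that $f$ is continuous. Sample it on $N^{-1}\Z^d$ with $N$ large and pass to $\Z$ by the Freiman isomorphism $m\mapsto\sum(2N)^{i-1}m_i$. This shows that $f$ correlates with $F(g(\lfloor Nx\rfloor)\Lambda)$, where $g$ lies in the group $P$ of polynomial maps $\R^d\to G$ adapted to the lower central series.

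To remove the integer part, let $\widetilde G=P\rtimes\R^d$, where $\tau_yp\tau_{-y}=p(\cdot+y)$. This group is nilpotent, with lattice $\widetilde\Lambda=\{p:p(\Z^d)\subseteq\Lambda\}\rtimes\Z^d$. Let $\phi:[0,1]^d\to[0,1]$ be continuous, zero on the boundary, and close to $1$ in $L^1$. Define $\widetilde F(\tau_\theta p\widetilde\Lambda)=\phi(\theta)F(p(0)\Lambda)$ for $\theta\in[0,1]^d$. Then
\[\widetilde F(\tau_{Nx}\,g\widetilde\Lambda)=\phi(\{Nx\})F(g(\lfloor Nx\rfloor)\Lambda),\]
which proves the claim.

Now suppose that $\|f\|_{U^s(L)}>0$, and divide $\T^d$ into cubes of side $1/\lceil1/L\rceil$. On a non-infinitesimal proportion of them the rescaled restriction of $f$ has $U^s$-norm at least some standard $\eta$. So on a non-infinitesimal proportion it correlates with nilsequences of a single type. Multiply these by signs and by a cutoff like $\phi$ on each cube, and add. A ball of radius $KL$ meets boundedly many cubes, so the sum belongs to $\cN(L)$. It correlates with $f$.
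\end{proof}

\subsection{Equidistribution}
Write $u=(x,t)\in B=[0,1]^{d+1}$. Suppose that either $(t_0,L)=(0,1)$, or $t_0\in[0,1]$ and $L$ is infinitesimal. Let $\cA=\cA(t_0,L)$ be the algebra of functions on $B$ that are polynomials, with hyperreal coefficients, in $x$ and the coordinates of the $\gamma_j^{(m)}(t_0+Lt)$, $m\geq0$. It is closed under differentiation.

\begin{lem}\label{tame}
Every non-zero $\vp\in\cA$ equals $c\,(P+o(1))$ uniformly on $B$, where $c>0$ is hyperreal and $P\neq0$ is standard and analytic. If $\vp$ is bounded, so are its derivatives. If $L$ is infinitesimal and $\vp$ is a polynomial of degree at most $D$ in $x$ and the $\gamma_j(t_0+Lt)$, then $P$ is a polynomial of degree bounded in terms of $D$ and $\gamma$.
\end{lem}

\begin{proof}
For $L=1$ the first claim is the equivalence of norms in finite dimensions. Let $L$ be infinitesimal. The coefficient in $\vp$ of a monomial in $x$ has the form $\psi(t_0+Lt)$, with $\psi$ in the hyperreal span of a finite-dimensional space of analytic functions. By compactness there is an $m$ such that $\|\psi\|_{C^{m+1}}\leq C\max_{i\leq m}|\psi^{(i)}(t_0)|$ on this space, uniformly in $t_0$. So the Taylor remainder of order $m+1$ is infinitesimal compared with the Taylor polynomial. This gives the first and third claims. Finally, if a derivative of $\vp$ equals $c(P+o(1))$ with $c$ unbounded, then integration shows that $\vp$ is unbounded.
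\end{proof}

An \emph{$\cA$-map} into a nilpotent group $H$ is a map $h$ such that the coordinates of $\log h$ lie in $\cA$. A \emph{horizontal character} is a continuous homomorphism $\chi:H\to\R$ that takes the lattice into $\Z$. We call $h$ \emph{irrational} if $\chi\circ h$ has unbounded oscillation on $B$ for every standard horizontal character $\chi\neq0$.

\begin{lem}\label{equi}
\textup{(a)} An $\cA$-map $g$ into $G$ with $g(0)=1$ factors as $g=\beta h$, where $\beta$ is a bounded $\cA$-map and $h$ is an irrational $\cA$-map into a rational subgroup, with $h(0)=1$. If $g$ is polynomial with coefficients in a given $\Q$-algebra, then so are $\beta$ and $h$.

\textup{(b)} If $h$ is an irrational $\cA$-map into $H$, and $F$ is continuous on $B\times H/\Lambda$, then
\[\int_BF(u,h(u)\Lambda)\,du\approx\int_B\int_{H/\Lambda}F(u,z)\,dz\,du.\]
\end{lem}

\begin{proof}
(a) If $\chi\neq0$ and $\chi\circ g$ is bounded, choose a rational $X$ with $\chi(\exp X)=1$. Then $g=\exp(\chi(g)X)\,g'$, where $g'$ takes values in $\ker\chi$. Repeat with $g'$.

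(b) We induct on $\dim H$. It suffices to treat functions $a(u)F(z)$, with $F$ complex valued and transforming by a character under the center $Z$. If $F$ is invariant under a non-trivial rational subgroup of $Z$, we pass to the quotient. So assume that $\dim Z=1$ and that the character is non-trivial. Let $\mu$ be the distribution of the standard part of $(u,h(u)\Lambda)$. We must show that $\int aF\,d\mu=0$. By induction, $\mu$ agrees with product measure on $Z$-invariant functions.

By irrationality some $(\partial_ih)h^{-1}$ is unbounded. By Lemma \ref{tame} it equals $c\,(X(u)+o(1))$, with $c$ unbounded and $X:B\to\fh$ standard, analytic and non-zero almost everywhere. Hence $h(u+re_i/c)h(u)^{-1}\approx\exp(rX(u))$ for bounded $r$, and $\mu$ is invariant under $(u,z)\mapsto(u,\exp(rX(u))z)$. We may therefore replace $F$ by
\[F_R(u,z)=\frac1R\int_0^RF(\exp(rX(u))z)\,dr.\]
As $|F_R|$ is $Z$-invariant, we get $|\int aF\,d\mu|\leq\|a\|_\infty\int_B\|F_R(u,\cdot)\|_2\,du$. By the mean ergodic theorem it remains to see that a vector in $L^2(H/\Lambda)$ fixed by $\exp(\R X)$, with $X\neq0$, is fixed by $Z$.

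This is Mautner's argument. If $[X,Y]\neq0$, let $X'=(\operatorname{ad}X)^kY$ be the last non-zero iterate. As $r\to\infty$, the elements $\exp(rX)\exp(br^{-k}Y)\exp(-rX)$ tend to $\exp(bX'/k!)$, and they move the vector by an amount tending to $0$. So the vector is fixed by $\exp(\R X')$. Since $X'$ lies in an earlier term of the upper central series than $X$, repeating this leads to $Z$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{curves}}\label{proofs}

In this section we assume Theorem \ref{GvN}. Taking $\gamma_i=0$ and averaging over $y$ the integrals $\int_B\prod_jf_j(y+\lm x+\lm\gamma_j(t))\,du$, we see from it that $T_\lm$ vanishes when $\|f_i\|_{U^s(\lm)}=0$. By Lemma \ref{inverse}, for every hyperreal $0<\lm\leq1$,
\begin{equation}\label{char}
T_\lm(f_1,\dots,f_n)=0\quad\text{if some }f_i\perp\cZ(\lm).
\end{equation}
We abbreviate $T_\lm(f,\dots,f)$ to $T_\lm(f)$.

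\subsection{Necessity of condition (iii)}
We treat both theorems at once. Suppose that every configuration of scale $1$ satisfies one of finitely many identities $\sum_j\vp_{l,j}(z_j)=1$, with $\vp_{l,j}$ homogeneous of degree $k_l\geq1$. Let $A$ be the set of $x$ for which every $\vp_{l,j}(x)$ is within $\VE$ of an integer. By Weyl's theorem the vector of these polynomials equidistributes in a subtorus, so $A$ has positive density.

If $A$ contains a configuration of scale $\lm$, then some $\lm^{k_l}$ is within $n\VE$ of an integer. In each interval $[m,m+1]$ with $m\geq1$ such $\lm$ form a set of measure $O(\VE)$. So for small $\VE$ each of these intervals contains a missing scale, and (i) fails. Rescaling $A\cap[-N/2,N/2]^d$ to the unit cube leaves no interval of scales longer than $3/N$, so (ii) fails too.

\subsection{Sufficiency in Theorem \ref{curves}}
We need a lower bound on average, and a factorization that is valid at all scales simultaneously.

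\begin{lem}\label{Varn}
There is $c_0=c_0(\alpha,n)>0$ such that $R^{-1}\int_0^RT_\lm(1_A)\,d\lm\geq c_0$ for all $R>0$ and all $A\subseteq\T^d$ with $|A|\geq\alpha$.
\end{lem}

\begin{proof}
By \cite{FK} there is $K$ such that every subset of $\{1,\dots,K\}^n$ of density at least $\alpha/2$ contains $k+me_1,\dots,k+me_n$ for some $k\in\{1,\dots,K\}^n$ and $1\leq m\leq K$. For fixed $\lm$ and $t$, the set $\{k:x+\lm\sum k_j\gamma_j(t)\in A\}$ has this density for a set of $x$ of measure at least $\alpha/2$. Hence $\sum_{m\leq K}T_{m\lm}(1_A)\geq\alpha/(2K^n)$. Integrate over $0<\lm\leq R/K$.
\end{proof}

Put $z(u)=(x+\gamma_j(t))_{j\leq n}$. A \emph{product map} is a polynomial map $(\R^d)^n\to G^n$ whose $j$th component depends only on $z_j$ and which is the identity at $0$. Product maps form a group. Let $\mathfrak o$ denote either the bounded or the infinitesimal hyperreals.

\begin{lem}\label{cone}
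Assume condition \textup{(iii)} of Theorem \ref{curves}. Every product map factors as $\beta h$, where $\beta,h$ are product maps, $\beta$ has coefficients in $\mathfrak o$, and for some rational $H\leq G^n$ the following hold.
\begin{itemize}
\item[(a)] $h(\lm z(u))\in H$ for all $\lm$ and all $u\in\R^d\times[0,1]$.
\item[(b)] For each horizontal character $\chi\neq0$ of $H$, write $\chi(h(\lm z(u)))=\sum_{k\geq1}\lm^ke_k(u)$. Then the oscillation $\|e_k\|$ of some $e_k$ on $B$ is not in $\mathfrak o$.
\end{itemize}
\end{lem}

\begin{proof}
Among the factorizations satisfying (a), take one with $\dim H$ minimal. Let $V_k$ be the finite-dimensional space of logarithms of product maps that are homogeneous of degree $k$ and take values in $\fh$ at every $z(u)$. By (a), the degree $k$ part of $\log h$ lies in $V_k$. The function $e_k$ is its image under the standard linear map $Y\mapsto\chi(\exp Y(z(\cdot)))$.

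Every function in the range of this map has the form $\sum_j\vp_j(x+\gamma_j(t))$ with $\vp_j$ homogeneous of degree $k$. By (iii) no such function is a non-zero constant, so oscillation is a norm on the range. If (b) fails, we can therefore choose preimages $Y_k\in V_k$ of the $e_k$ with coefficients in $\mathfrak o$. Moving $\exp(\sum Y_k)$ from $h$ into $\beta$ then replaces $H$ by $\ker\chi$, a contradiction.
\end{proof}

\begin{proof}[Proof that \textup{(iii)} implies \textup{(i)}]
Let $0<\alpha<\delta^*(A)$. Choose a cube of unbounded side $1/\rho$ on which $A$ has density at least $\alpha$. Rescale it to $\T^d$ and let $f$ be the resulting indicator function. Let $\cZ$ be generated by all $\cZ(L)$ with $L/\rho$ unbounded. Choose such an $L$, and $\psi\in\cN(L)$ with values in $[0,1]$, so that $\|\E(f|\cZ)-\psi\|_1<c_0/(10n)$. By (\ref{char}),
\begin{equation}\label{close}
|T_{\lm\rho}(f)-T_{\lm\rho}(\psi)|\leq c_0/5
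\end{equation}
for all unbounded $\lm\leq1/\rho$. By underspill this also holds for all sufficiently large bounded $\lm$.

We have $T_{\lm\rho}(\psi)=\int I_y(\lm)\,dy$, where $I_y(\lm)=\int_B\prod_j\psi(y+\lm\rho z_j(u))\,du$. Fix $y$ and write $\psi(y+\rho w)=F(b\,g(w)\Lambda)$ for $|w|\leq L/\rho$. Apply Lemma \ref{cone} to $(g(z_j))_j$, with $\mathfrak o$ the infinitesimals.

For a given $\chi$, let $k$ be the largest index for which $\|e_k\|/\max_l\|e_l\|$ is not infinitesimal. For all sufficiently small unbounded $\lm$, the number $\lm^k\|e_k\|$ is unbounded and infinitely larger than every other $\lm^l\|e_l\|$. By countable saturation, a single unbounded threshold serves for all $\chi$ and also ensures that $\beta(\lm z(u))\approx1$. For unbounded $\lm$ below it, $h(\lm z(u))$ is irrational in $H$. So by Lemma \ref{equi} the standard part of $I_y(\lm)$ is a number $I_y$ independent of $\lm$.

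By underspill, the standard part of $I_y(\lm_m)$ tends to $I_y$ for every sequence of bounded $\lm_m\to\infty$. By dominated convergence, the standard part of $T_{\lm\rho}(\psi)$ has a limit as $\lm\to\infty$ through bounded values. By Lemma \ref{Varn} and (\ref{close}) this limit is at least $4c_0/5$. Hence $T_{\lm\rho}(f)\geq c_0/2$ for all large standard $\lm$. Configurations that wrap around the torus contribute infinitesimally, so (i) follows by transfer.
\end{proof}

\begin{proof}[Proof that \textup{(iii)} implies \textup{(ii)}]
By rescaling and compactness, it suffices to consider an internal $A\subseteq[0,1/2]^d$ with $|A|\geq\alpha$, and to find an interval of scales of non-infinitesimal length. Fix a standard $R\leq1$ so small that configurations in $A\subseteq\T^d$ of scale at most $R$ cannot wrap around. By (\ref{same}) and (\ref{char}) there is $\psi\in\cN(1)$ with $|T_\lm(1_A)-T_\lm(\psi)|\leq c_0/5$ for all non-infinitesimal $\lm\leq R$.

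Write $\psi(w)=F(b\,g(w)\Lambda)$ on a large ball, and apply Lemma \ref{cone} with $\mathfrak o$ the bounded numbers. For each $\chi$, the standard part of $\sum\lm^ke_k/\max_l\|e_l\|$, taken modulo constant functions, is a non-zero vector valued polynomial in $\lm$. Let $\Sigma$ be the countable set of zeros of these polynomials.

If $\lm\approx\lm_0$ for a standard $\lm_0\in(0,R)\setminus\Sigma$, then $h((x+\lm\gamma_j(t))_j)$ is irrational in $H$. By Lemma \ref{equi}, the standard part of $T_\lm(\psi)$ then depends only on $\lm_0$. Almost every $\lm\leq R$ is of this form, so by Lemma \ref{Varn} we can choose $\lm_0$ such that this value exceeds $3c_0/5$. Thus $T_\lm(1_A)>0$ for all $\lm\approx\lm_0$, and by overspill on a standard interval.
\end{proof}

\subsection{Sufficiency in Theorem \ref{main}}
A semialgebraic set is a finite union of analytic images of open cubes \cite[Section 2.9]{BCR}. By (iii), one of these images $\zeta((-1,1)^e)$ lies in no hypersurface (\ref{hyp}). By analyticity the same is true of $S=\zeta([-1/2,1/2]^e)$.

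Choose one-parameter groups $R_1,\dots,R_M$ of rotations in coordinate planes whose product is $SO(d)$, and rationally independent numbers $\theta_1,\dots,\theta_M,\theta'_1,\dots,\theta'_e$. Put
\[R(t)=R_1(\theta_1t)\cdots R_M(\theta_Mt),\qquad\gamma_j(t)=R(t)\,\zeta_j(\tfrac12\cos\theta_1't,\dots,\tfrac12\cos\theta_e't).\]
Then $\gamma$ is analytic on $\R$, and its image is dense in $\{(Uz_j)_j:U\in SO(d),\,z\in S\}\subseteq S_\Gamma$. So an analytic identity that holds along $\gamma([0,1])$ holds on this whole set.

Suppose that $\sum c_je^{\xi\cdot\gamma_j}=0$ with $\xi\neq0$. Then $\sum c_je^{\xi\cdot R(t)z_j}=0$ for any fixed $z\in S$. The exponents are entire in $t$, and their differences are non-constant because the $z_j$ are distinct. By Borel's theorem \cite[Chapter VII]{La} such exponentials are linearly independent. So $\gamma$ is non-resonant.

Next suppose that $\sum\vp_j(x+\gamma_j(t))=1$, with $\vp_j$ homogeneous of degree $k\geq1$. Then $\sum\vp_j(Uz_j)=1$ for all $U\in SO(d)$ and $z\in S$. Averaging over $U$ gives $\sum c_j|z_j|^k=1$, where $c_j$ is the mean of $\vp_j$ on the unit sphere. These means vanish for odd $k$, so $k$ is even, contrary to the choice of $S$. Theorem \ref{curves} now applies.\qed

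\subsection{Proof of the corollaries}
For Corollary \ref{lp}, let $w(t)$ be an arc of the $\ell^p$ unit circle in the open first quadrant, and let $\gamma_j=(j-1)w$. This is non-resonant, since the powers of the non-constant function $e^{\xi\cdot w(t)}$ are independent. If (iii) fails in degree $k$, then by homogeneity $\sum_j\vp_j(x+(j-1)w)=P(w)$ identically, where $P$ is a polynomial equal to $\|w\|_{\ell^p}^k$ on the quadrant. The operators $\prod_jh_j\cdot(\nabla_w-(j-1)\nabla_x)$ annihilate the left side, so $k\leq n-1$. But $P(1,\tau)=1+(k/p)\tau^p+o(\tau^p)$ as $\tau\to0^+$, which forces $p$ to be an integer at most $k$.

For Corollary \ref{weak}, rescale and periodize, and let the $f_j$ be terms of unbounded index in weak$^*$ convergent sequences. Their conditional expectations $\bar f_j$ on the standard Borel sets are the weak limits, so we need $T_1(f_1,\dots,f_n)=T_1(\bar f_1,\dots,\bar f_n)$. By (\ref{char}) and approximation it suffices to prove this for $f_j\in\cN(1)$. By Lemma \ref{equi} we then have $f_j(w)\approx F_j(w,h_j(w)\Lambda_j)$, with $h_j$ polynomial and irrational in some $H_j$, and $\bar f_j(w)=\int F_j(w,z)\,dz$. By hypothesis the map $(\vp_j)\mapsto\sum\vp_j(x+\gamma_j(t))$ is injective on polynomials modulo constants. Hence $(h_j(x+\gamma_j(t)))_j$ is irrational in $\prod H_j$, and Lemma \ref{equi} gives the claim.\qed

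\section{Reducing Theorem \ref{GvN} to Structured Functions}\label{ito}

Write $T=T_1$. In Section \ref{structured} we prove the following.

\begin{propn}[The Structured Case]\label{key}
There is $s$, and for each standard $\eta>0$ a standard $c>0$, with the following property. Let $L$ be infinitesimal and $f_1,\dots,f_n:\T^d\to[-1,1]$, with $f_j$ measurable with respect to $\cZ(L)$ for $j\neq i$. If $|T(f_1,\dots,f_n)|\geq\eta$, then $\|f_i\|_{U^s(L)}\geq c$.
\end{propn}

It is essential that $s$ and $c$ do not depend on the nilsequences involved, and that the conclusion holds at the same scale $L$. To deduce Theorem \ref{GvN} we also need a compactness property of pairs.

\begin{lem}\label{compact}
Let $i\neq j$ and let $W$ be a bounded internal function. The operator $S_W$ on $L^2$ of the Loeb measure defined by
\[\langle S_Wa,b\rangle=\iint W(x,t)\,a(x+\gamma_i(t))\,b(x+\gamma_j(t))\,dx\,dt\]
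is compact. Its norm tends to $0$ if $\|W\|_1\to0$ with $W$ uniformly bounded.
\end{lem}

\begin{proof}
Assume $|W|\leq1$. Let $\nu$ be the image of Lebesgue measure under $\gamma_i-\gamma_j$, and $\tilde\nu$ its reflection. Almost every $d$ values of $\gamma_i'-\gamma_j'$ are linearly independent, so $(\nu*\tilde\nu)^{*d}$ has a standard density $k\in L^1(\T^d)$. The internal operator $(S_W^*S_W)^d$ therefore has a kernel $K$ with $|K(y,y')|\leq k(y-y')$ and $\iint|K|\leq\|W\|_1$.

By Schur's test, the part of $K$ where $k>M$ has operator norm at most $\int_{k>M}k$. The rest has Hilbert--Schmidt norm at most $(M\|W\|_1)^{1/2}$. Both bounds pass to the Loeb space, the second by testing on finite orthonormal systems. Letting $M\to\infty$ gives both claims for $(S_W^*S_W)^d$, and hence for $S_W$.
\end{proof}

\begin{proof}[Proof that Proposition \ref{key} implies Theorem \ref{GvN}]
Fix internal $f_j:\T^d\to[-1,1]$, and for a $\sigma$-algebra $\cZ$ put
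\[\Phi(\cZ)=T(\E(f_1|\cZ),\dots,\E(f_n|\cZ)),\qquad e(\cZ)=\sum_j\|\E(f_j|\cZ)\|_2^2.\]
We will show that
\begin{equation}\label{const}
T(f_1,\dots,f_n)=\Phi(\cZ(L_1))\quad\text{for every infinitesimal }L_1.
\end{equation}

By transfer of the density of step functions in $L^1$, the $f_j$ are $\cZ(L_0)$-measurable for some $L_0<L_1$. A \emph{cut} is a possibly external partition of $[L_0,L_1]$ into non-empty sets $I^-<I^+$. It determines the $\sigma$-algebras
\[\cZ^-=\bigcap_{L\in I^-}\cZ(L)\ \supseteq\ \cZ^+=\bigvee_{L\in I^+}\cZ(L).\]
Let $\mathcal C$ be the chain formed by all of these and the $\cZ(L)$ with $L_0\leq L\leq L_1$. Statement (\ref{linear}) says that the function representing the linear form $f_i\mapsto T(f_1,\dots,f_n)$ is $\cZ(L)$-measurable whenever the other $f_j$ are. This property passes to intersections and increasing joins, so (\ref{linear}) holds for every member of $\mathcal C$.

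\emph{Step 1: $\Phi(\cZ^-)=\Phi(\cZ^+)$ for every cut.}
Otherwise, by telescoping, $T(a_1,\dots,a_n)\neq0$ for some bounded $\cZ^-$-measurable $a_j$ with some $a_i\perp\cZ^+$. Represent $a_i$ by an internal function. By Proposition \ref{key} there is a standard $c>0$ with $\|a_i\|_{U^s(L)}\geq c$ for all $L\in I^-$. By Lemma \ref{inverse} this norm is infinitesimal for all $L\in I^+$. Hence $I^-$ is internal, and has a supremum. There are then $L\in I^-$ and $L'\in I^+$ with $L'\leq2L$, so $\cZ^-=\cZ^+$ by (\ref{same}). This is a contradiction.

\emph{Step 2: Parametrizing by energy.}
The set $E=e(\mathcal C)\subseteq\R$ is the closure of the set of values $e(\cZ(L))$, so it is compact. By Pythagoras, $|\Phi(\cZ)-\Phi(\cZ')|\leq n|e(\cZ)-e(\cZ')|^{1/2}$ on $\mathcal C$. We may thus regard $\Phi$ as a continuous function on $E$. The endpoints of any gap of $E$ are $e(\cZ^+)$ and $e(\cZ^-)$ for some cut. By Step 1, $\Phi$ extends to a continuous function on the convex hull of $E$ that is constant on the gaps. To prove (\ref{const}) it suffices to show that its right derivative is zero everywhere.

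\emph{Step 3: The derivative.}
We need only show that $\Phi(\cZ_m)-\Phi(\cZ)=o(h_m)$ whenever $\cZ,\cZ_m\in\mathcal C$ and $h_m=e(\cZ_m)-e(\cZ)$ decreases strictly to $0$. Let $a_j=\E(f_j|\cZ)$ and $b_{j,m}=\E(f_j|\cZ_m)-a_j$, so that $\sum_j\|b_{j,m}\|_2^2=h_m$. Put $\cZ_\infty=\bigcap\cZ_m$. Then $a_j=\E(f_j|\cZ_\infty)$, and for any $\psi\in L^2$,
\[|\langle b_{j,m},\psi\rangle|\leq h_m^{1/2}\,\|\E(\psi|\cZ_m)-\E(\psi|\cZ_\infty)\|_2.\]
Thus $h_m^{-1/2}b_{j,m}\to0$ weakly.

Now expand $\Phi(\cZ_m)=T(a_1+b_{1,m},\dots,a_n+b_{n,m})$. The terms with exactly one factor $b$ vanish by (\ref{linear}). Grouping the others according to the first two such factors gives
\[\Phi(\cZ_m)-\Phi(\cZ)=\sum_{i<j}\langle S_{W_{i,j,m}}b_{i,m},b_{j,m}\rangle.\]
Here $W_{i,j,m}$ is the product of the $a_k$ with $k<j$, $k\neq i$, and the $a_k+b_{k,m}$ with $k>j$, each evaluated at $x+\gamma_k(t)$. These weights are bounded by $1$ and converge in $L^1$. By Lemma \ref{compact} the operators converge in norm to compact operators, so every term is $o(h_m)$. This proves (\ref{const}).

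\emph{Step 4: Conclusion.}
In Theorem \ref{GvN} we may take $\gamma_i=0$ and truncate the other functions to a fixed ball. After rescaling $\gamma$ and the functions by a fixed factor, the integral becomes a constant multiple of $T$. If the theorem fails, we obtain internal $f_j$ with $|T(f_1,\dots,f_n)|\geq\eta$ and $\|f_i\|_{U^s(L)}\approx0$ for every standard $L$. By overspill the latter holds also for some infinitesimal $L$. By (\ref{const}) and (\ref{linear}) we can replace $f_j$ by $\E(f_j|\cZ(L))$ for all $j\neq i$ without changing $T$. This contradicts Proposition \ref{key}.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{structured}

We will express the count on a typical box of side $L$ in terms of a nilpotent group whose step is at most $n$, and polynomial maps whose degrees depend only on $\gamma$. We first estimate such expressions. The dimension of the group will be irrelevant.

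\subsection{Two uniform estimates}
The two lemmas of this subsection are standard statements, to be used by transfer.

\begin{lem}\label{PET}
Given $r$ and $n$ there are $k$, $C$ and indices $j(1),\dots,j(k)\in\{2,\dots,n\}$ with the following property. Let $\Omega=K/\Lambda$ be a nilmanifold of step at most $r$, let $\kappa_j:\R^{d+1}\to K$ be polynomial of degree at most $r$, and let $|a_j|\leq r$. If $f$ is supported in $[0,1]^d$ and $|f|,|F_j|\leq1$, then
\begin{multline*}
\Bigl|\int_Bf(x)\int_\Omega\prod_{j=2}^nF_j(x+ta_j,\kappa_j(u)\omega)\,d\omega\,du\Bigr|^{2^k}\\
\leq C\int_{[-1,1]^k}\Bigl|\int\Delta_{h_1a_{j(1)}}\cdots\Delta_{h_ka_{j(k)}}f\,dx\Bigr|\,dh.
\end{multline*}
\end{lem}

\begin{proof}
Let $\mathfrak k^{(l)}$ be the lower central series of the Lie algebra of $K$, starting at $l=1$, and let $\mathcal P_m$ be the polynomials of degree at most $m$. The Lie algebra $\fp=\sum_l\mathfrak k^{(l)}\otimes\mathcal P_{lr}$ contains every $\log\kappa_j$. Consider the subspaces
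\[\mathfrak k^{(l)}\otimes\mathcal P_m+\sum_{l'>l}\mathfrak k^{(l')}\otimes\mathcal P_{l'r},\qquad0\leq m\leq lr.\]
Ordered by increasing $l$ and then decreasing $m$, they form a central series $\fp=\fp_1\supseteq\dots\supseteq\fp_R=0$ whose length depends only on $r$. Translations act trivially on its successive quotients. If $\log p\in\fp_i\setminus\fp_{i+1}$, we call $i$ the \emph{level} of $p$, and the image of $\log p$ in $\fp_i/\fp_{i+1}$ its \emph{class}.

Consider more generally integrals of a weight $\Psi(u)$, supported in $B$, against a product of factors $F(x+ta_j,p(u)\omega)$. Here $p$ runs over a finite list in $\exp\fp$ for each $j$, and each factor has its own $F$. Initially $\Psi(u)=f(x)1_{[0,1]}(t)$.

A \emph{move} on the $j$th list goes as follows. Choose a non-identity entry $p_*$ of maximal level, or $p_*=1$ if there is none, and replace $\omega$ by $p_*(u)^{-1}\omega$. The factors of the $j$th list that now have $p=1$ are constant in the direction $v_j=(-a_j,1)$. Remove them by Cauchy--Schwarz in this direction. This bounds the square of the integral by a constant times an average, over $|h|\leq1$, of absolute values of integrals of the same kind. These have weight $\Delta_{hv_j}\Psi$, and each remaining entry $p$ of every list is replaced by $pp_*^{-1}$ and its translate by $hv_j$.

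After one move the $j$th list has no identity entries. Each further move leaves unchanged its classes of level smaller than that of $p_*$, and reduces by one the number of its classes of that level. So the vector counting classes by level decreases lexicographically, while the length of the list at most doubles. By K\"onig's lemma the list is empty after a number of moves bounded in terms of $R$ and its initial length. Making extra moves if necessary, we use exactly this number, whatever the values of $h$.

Emptying the lists in turn leaves only the integral of the differenced weight. H\"older's inequality and integration in $t$ give the result.
\end{proof}

\begin{lem}\label{concat}
Let $b_1,\dots,b_k:[0,1]\to\R^d$ be analytic curves, none lying in a proper subspace. There is $s$, and for each $\eta>0$ there is $c>0$, such that for $f:[0,1]^d\to[-1,1]$,
\[\int_0^1\!\!\int_{[-1,1]^k}\Bigl|\int\Delta_{h_1b_1(t)}\cdots\Delta_{h_kb_k(t)}f\,dx\Bigr|\,dh\,dt\geq\eta\quad\Longrightarrow\quad\|f\|_{U^s}\geq c.\]
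\end{lem}

\begin{proof}
Regard $f$ as a function on a large torus with normalized measure. A \emph{progression} of rank $r$ is the distribution of $\sum_{i\leq r}\tau_iv_i$, with the $\tau_i$ independent and uniform in $[-1,1]$. For progressions $Q_1,\dots,Q_m$ put
\[\|f\|_{Q_1,\dots,Q_m}^{2^m}=\E_{h_i,h_i'\sim Q_i}\int\Delta_{h_1-h_1'}\cdots\Delta_{h_m-h_m'}f.\]
The Bessel inequality for box norms \cite[Theorem 1.24]{TZ} states that, given $m$, $\eta$ and a bound on the ranks, there is $\VE>0$ such that
\[\E_t\|f\|_{Q_1(t),\dots,Q_m(t)}\geq\eta\quad\Longrightarrow\quad\E_{t,t'}\|f\|_{(\VE Q_a(t)+\VE Q_b(t'))_{a,b\leq m}}\geq\VE.\]
It is stated there for finite families of discrete progressions. The version for continuous families follows by taking Riemann sums.

One application of Cauchy--Schwarz turns our assumption into the hypothesis of this implication, with $m=k+1$ and rank one progressions generated by $b_1(t),\dots,b_k(t),b_1(t)$. Apply the implication $d$ times. We obtain a lower bound for an average, over $t_1,\dots,t_{2^d}$, of box norms of some fixed order $s-1$. Each progression involved has among its generators fixed multiples of $b_{i_1}(t_1),\dots,b_{i_d}(t_d)$, for some indices $i_1,\dots,i_d$.

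Outside a set of parameters of small measure, all the determinants $\det(b_{i_1}(t_1),\dots,b_{i_d}(t_d))$ are bounded away from $0$. The progressions then have bounded densities. Hence $\int|\int\Delta_{h_1}\cdots\Delta_{h_{s-1}}f\,dx|\,dh$ is bounded below, and by Cauchy--Schwarz so is $\|f\|_{U^s}$.
\end{proof}

\subsection{Polynomial relations at a generic point}
Let $L$ be infinitesimal and $t_0\in[0,1]$. Put $a_j=\gamma_j'(t_0)$ and
\[w_j(u)=x+L^{-1}\bigl(\gamma_j(t_0+Lt)-\gamma_j(t_0)\bigr)\approx x+ta_j.\]
The coordinates of $w_j$ lie in $\cA=\cA(t_0,L)$.

Let $\mathcal R$ be the countable $\Q$-algebra generated by the coordinates of all the functions $\gamma_j^{(m)}$. Given a $\Q$-algebra $R$ of hyperreals containing $L$, we call $t_0$ \emph{generic for $R$} if
\begin{equation}\label{generic}
\sup_{[0,1]}|P|=O(|P(t_0)|)
\end{equation}
for every $R$-linear combination $P$ of functions in $\mathcal R$. By Lemma \ref{tame}, each single $P$ satisfies (\ref{generic}) for almost every $t_0$.

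\begin{lem}\label{wronski}
There is $s_0=s_0(\gamma)$ with the following property. Let $\vp_1,\dots,\vp_n$ be polynomials on $\R^d$. Suppose that $\vp_i$ has coefficients in $R$ and that $t_0$ is generic for $R$.
\begin{itemize}
\item[(a)] If $\vp_i(w_i(u))+\vp_j(w_j(u))$ is bounded on $B$ for some $j\neq i$, then all non-constant coefficients of $\vp_i$ are bounded.
\item[(b)] If $\sum_j\vp_j(w_j(u))$ is bounded on $B$, then all coefficients of $\vp_i$ of degree at least $s_0$ are bounded.
\end{itemize}
\end{lem}

\begin{proof}
By Lemma \ref{tame} we may differentiate the hypotheses. For (a), apply $\partial_t-a_j\cdot\nabla_x$ at $t=0$. This shows that $(\gamma_i'-\gamma_j')(t_0)\cdot\nabla\vp_i$ has bounded coefficients. By (\ref{generic}) the same is true with any $t$ in place of $t_0$, and the vectors $(\gamma_i'-\gamma_j')(t)$ span $\R^d$.

For (b), put
\[E_{m,j}(t;\xi,\tau)=\tau^me^{-\xi\cdot\gamma_j(t)/\tau}\,\partial_t^me^{\xi\cdot\gamma_j(t)/\tau},\qquad W=\det(E_{m,j})_{0\leq m<n,\ 1\leq j\leq n}.\]
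These are polynomials in $(\xi,\tau)$ with coefficients in $\mathcal R$, and $E_{m,j}(t;\xi,0)=(\xi\cdot\gamma_j'(t))^m$. The $m$th derivative in $t$ of $\sum_j\vp_j(w_j(u))$ at $t=0$ is $\sum_jE_{m,j}(t_0;\nabla,L)\vp_j$. By Cramer's rule, $W(t_0;\nabla,L)\vp_i$ has bounded coefficients. By (\ref{generic}), so does $W(t;\nabla,L)\vp_i$ for every $t$.

Let $(\xi,\tau)\in\C^{d+1}$ with $\xi\neq0$. If $\tau\neq0$, then $W(\cdot\,;\xi,\tau)$ is a nowhere vanishing multiple of the Wronskian of the functions $e^{\xi\cdot\gamma_j/\tau}$. If $\tau=0$, it equals $\prod_{j<l}\xi\cdot(\gamma_l'-\gamma_j')$. By non-resonance and analyticity, it is not identically zero in either case. So the common zeros of the polynomials $W(t;\cdot,\cdot)$, with $t$ standard, lie in $\{\xi=0\}$. By the Nullstellensatz the ideal they generate contains all monomials in $\xi$ of some degree $s_0$. Substituting $(\nabla,L)$ for $(\xi,\tau)$ shows that all derivatives of $\vp_i$ of order $s_0$ have bounded coefficients.
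\end{proof}

We will also use coordinates on homogeneous spaces. Let $\fg=\fn^1\supseteq\fn^2\supseteq\cdots$ be a central series of length at most $n$, and let $H\leq G$. Choose a complement $\fs$ of $\fh$ such that $\fn^l=(\fs\cap\fn^l)\oplus(\fh\cap\fn^l)$ for all $l$. Solving the Baker--Campbell--Hausdorff formula by at most $n$ iterations shows that each $g\in G$ has a unique expression
\begin{equation}\label{section}
g=\exp(S(g))\,h,\qquad S(g)\in\fs,\quad h\in H,
\end{equation}
and that $S$ is a polynomial in $\log g$ of degree bounded in terms of $n$ alone. We say that $g$ is \emph{bounded modulo $H$} if $gH$ contains a bounded element, or equivalently if $S(g)$ is bounded. If $Y$ lies in the last non-zero term of the series, then $S(\exp(Y)g)-S(g)$ is the $\fs$-component of $Y$.

\subsection{Completing the proof of Proposition \ref{key}}
We may take $i=1$ and $\gamma_1=0$. By (\ref{linear}) and Lemma \ref{inverse}, replacing $f_1$ by $\E(f_1|\cZ(L))$ changes neither $T$ nor its $U^s(L)$-norm. By approximation we may then assume that every $f_j$ lies in $\cN(L)$. With $y_j=y+\gamma_j(t_0)$ we have
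\[T(f_1,\dots,f_n)\approx\int_0^1\!\!\int_{\T^d}I(y,t_0)\,dy\,dt_0,\qquad I(y,t_0)=\int_B\prod_{j=1}^nf_j(y_j+Lw_j(u))\,du.\]
We will find $k$, $C$ and $j(1),\dots,j(k)$, depending only on $\gamma$, such that
\begin{equation}\label{goal}
|I(y,t_0)|^{2^k}\leq C\int_{[-1,1]^k}\Bigl|\int\Delta_{h_1a_{j(1)}}\cdots\Delta_{h_ka_{j(k)}}(f_1)_{y,L}\,dx\Bigr|\,dh+o(1)
\end{equation}
for almost every $(y,t_0)$. If $|T|\geq\eta$, then Lemma \ref{concat} applies to $(f_1)_{y,L}$ for a set of $y$ whose measure is bounded below in terms of $\eta$ and $\gamma$. The proposition follows.

\emph{Step 1: Choosing a generic point.}
For each $j$ and $y$, write $f_j(y+Lw)=F(b\,g(w)\Lambda)$ on a ball containing $w_j(B)$, with $g(0)=1$ and $b$ bounded. We can take $b$ and $g$ to be internal measurable functions of $y$, by making the choices on an $L$-net and translating. Let $R_j(y)$ be the $\Q$-algebra generated by $L$ and the coefficients of $g$. Its elements are the values of countably many internal functions of $y$. Since $(y,t_0)\mapsto(y_j,t_0)$ preserves measure, Fubini's theorem for Loeb measures shows that for almost every $(y,t_0)$ the point $t_0$ is generic for each $R_j=R_j(y_j)$. Fix such a pair.

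Apply Lemma \ref{equi}(a), and absorb the bounded factors into $F$. This gives
\[f_j(y_j+Lw)\approx F_j(w,g_j(w)\Lambda_j),\]
where $F_j$ is standard, continuous and bounded by $1$. The polynomial map $g_j$ is irrational in a group $G_j$, has coefficients in $R_j$, and satisfies $g_j(0)=1$. Put $G=\prod G_j$ and $\Lambda=\prod\Lambda_j$. Apply Lemma \ref{equi}(a) once more to write
\[g(u):=(g_j(w_j(u)))_j=\beta(u)h(u),\]
with $\beta$ bounded and $h$ irrational in a rational subgroup $H\leq G$.

\emph{Step 2: Bounding the step.}
The group $H$ projects onto $G_i\times G_j$ whenever $i\neq j$. Otherwise its image would be annihilated by a non-zero horizontal character $(\chi_i,\chi_j)$, and $\chi_i(g_i(w_i(u)))+\chi_j(g_j(w_j(u)))$ would be bounded. By Lemma \ref{wronski}(a) this contradicts the irrationality of $g_i$ or $g_j$.

It follows that $\fh$ contains the term $\fg^{(n-1)}$ of the lower central series. Indeed, given $X_2,\dots,X_n\in\fg_1$, choose $Y_j\in\fh$ with first component $X_j$ and $j$th component $0$. Then $[Y_2,[\dots,Y_n]]=[X_2,[\dots,X_n]]$, and the other factors are treated in the same way.

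Define the rational subspaces
\[\fn_j^l=\fg_j\cap(\fh+\fg^{(l)}),\qquad\fn^l=\bigoplus_j\fn^l_j.\]
Since $\fh$ projects onto $\fg_j$, we have $[\fg_j,\fn_j^l]=[\fh,\fn_j^l]\subseteq\fn_j^{l+1}$. Thus
\[\fn^1=\fg,\qquad[\fg,\fn^l]\subseteq\fn^{l+1},\qquad\fn^{n-1}\subseteq\fh,\qquad\fg_j\cap(\fh+\fn^l)=\fn_j^l.\]

\emph{Step 3: Bounding the degree.}
We claim that for $1\leq l\leq n-1$ there is $D_l$, depending only on $\gamma$, and there are factorizations $g_j=\beta_jp_j$ with the following properties. The map $\beta_j$ is polynomial with bounded coefficients. The map $p_j$ is polynomial with coefficients in $R_j$, and those of degree greater than $D_l$ lie in $\fn_j^l$. For $l=1$ take $p_j=g_j$ and $D_1=0$.

Given the claim for $l\leq n-2$, work modulo the ideal $\fn^{l+1}$. Write $\log p_j=X_j+Y_j$, where $X_j$ consists of the terms of degree at most $D_l$. Then $Y_j$ takes values in $\fn^l_j$, which is now central. The map $p(u)=(p_j(w_j(u)))_j$ is bounded modulo $H$. Let $\ell=(\ell_j)$ be a rational linear functional that vanishes on $\fh+\fn^{l+1}$. By (\ref{section}) and the remark after it,
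\[\ell\bigl(S(\exp(X_j(w_j(u)))_j)\bigr)+\sum_j\ell_j\bigl(Y_j(w_j(u))\bigr)\]
is bounded. The first term is a polynomial in $x$ of degree at most some $D'\geq D_l$ that depends only on $D_l$ and $n$. Remove it by differentiating $D'+1$ times in $x$, and apply Lemma \ref{wronski}(b). We find that the coefficients of $\ell_j\circ Y_j$ of degree greater than $D_{l+1}=D'+s_0$ are bounded.

The common kernel of the $\ell_j$, as $\ell$ varies, is $\fn_j^{l+1}$. So the part of $Y_j$ of degree greater than $D_{l+1}$ has a bounded projection $Y_j'$ to a rational complement of $\fn_j^{l+1}$ in $\fn_j^l$. Moving $\exp(Y_j')$ from $p_j$ into $\beta_j$ gives the claim for $l+1$.

\emph{Step 4: Averaging over the fibers.}
Let $K$ be the kernel of the projection $H\to G_1$. It is a normal rational subgroup of $H$. By Step 2 it projects onto $G_j$ for each $j\geq2$. Up to an infinitesimal, the integrand of $I(y,t_0)$ is a standard continuous function of $u$ and $h(u)(H\cap\Lambda)$. Averaging this function over $K$ does not change its integral over $H/(H\cap\Lambda)$. Applying Lemma \ref{equi}(b) to it and to its average gives
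\[I(y,t_0)\approx\int_Bf_1(y+Lx)\int_{K/(K\cap\Lambda)}\prod_{j=2}^nF_j\bigl(x+ta_j,\,g_j(w_j(u))\,k_j\Lambda_j\bigr)\,dk\,du.\]

Take the factorizations of Step 3 with $l=n-1$, and absorb $\beta_j$ into $F_j$. This replaces $g_j$ by $p_j$. For $j\geq2$ the normal subgroup $\exp\fn_j^{n-1}$ lies in $K$, so we may average $F_j$ over it. We can therefore pass, in the inner integral, to the quotient of $G$ by $\exp\fn^{n-1}$. Keeping the same notation, $K$ is still the kernel of $H\to G_1$. But now $G$ has step at most $n$, and each $p_j$ has degree at most $D_{n-1}$.

\emph{Step 5: Replacing the curves by polynomials.}
The inner integral depends on $p(u)$ only through the coset $p(u)K$. Let $\sigma:G_1\to H$ be a section of the projection that is linear in exponential coordinates. It induces the isomorphism $G_1\to H/K$. Let $b(u)=\exp S(p(u))$, which is bounded, and let $b_1(u)$ be its first component. Since $w_1(u)=x$, the element $b(u)^{-1}p(u)$ of $H$ has first component $b_1(u)^{-1}p_1(x)$. Therefore
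\[p(u)K=b'(u)\,\sigma(p_1(x))K,\qquad b'(u)=b(u)\,\sigma(b_1(u))^{-1}.\]
The coordinates of $\log b'$ are bounded, and are polynomials in the $w_j(u)$ of degree bounded in terms of $\gamma$. By Lemma \ref{tame}, $b'$ is infinitely close to a standard polynomial map $b''$ of degree bounded in terms of $\gamma$. With an infinitesimal error we may thus replace $p(u)$ by $q(u)=b''(u)\sigma(p_1(x))$. This is a polynomial map of $u$, again of degree bounded in terms of $\gamma$.

Finally, for each $j\geq2$ use a linear section of the projection $K\to G_j$ to lift the $j$th component of $q$ to a polynomial map $\kappa_j:\R^{d+1}\to K$ of the same degree. Regard $F_j$ as a function on $\R^d\times\Omega$, where $\Omega=K/(K\cap\Lambda)$. Then
\[I(y,t_0)\approx\int_B(f_1)_{y,L}(x)\int_\Omega\prod_{j=2}^nF_j(x+ta_j,\kappa_j(u)\omega)\,d\omega\,du.\]
Lemma \ref{PET}, with $r$ depending only on $\gamma$, now gives (\ref{goal}).\qed

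\begin{thebibliography}{99}

\bibitem{BL} {\sc V. Bergelson and A. Leibman}, {\em Polynomial extensions of van der Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc. 9 (1996), 725--753.

\bibitem{BCR} {\sc J. Bochnak, M. Coste and M.-F. Roy}, {\em Real Algebraic Geometry}, Springer, 1998.

\bibitem{B} {\sc J. Bourgain}, {\em A Szemer\'edi type theorem for sets of positive density in $\R^k$}, Israel J. Math. 54 (1986), 307--316.

\bibitem{C1} {\sc M. Christ}, {\em On trilinear oscillatory integral inequalities and related topics}, arXiv:2007.12753.

\bibitem{C2} {\sc M. Christ}, {\em On implicitly oscillatory quadrilinear integrals}, preprint, 2022.

\bibitem{CMP} {\sc B. Cook, \'A. Magyar and M. Pramanik}, {\em A Roth-type theorem for dense subsets of $\R^d$}, Bull. Lond. Math. Soc. 49 (2017), 676--689.

\bibitem{DK} {\sc P. Durcik and V. Kova\v c}, {\em A Szemer\'edi-type theorem for subsets of the unit cube}, Anal. PDE 15 (2022), 507--549.

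\bibitem{FM} {\sc K. J. Falconer and J. M. Marstrand}, {\em Plane sets with positive density at infinity contain all large distances}, Bull. London Math. Soc. 18 (1986), 471--474.

\bibitem{Fr} {\sc N. Frantzikinakis}, {\em Multiple correlation sequences and nilsequences}, Invent. Math. 202 (2015), 875--892.

\bibitem{FK} {\sc H. Furstenberg and Y. Katznelson}, {\em An ergodic Szemer\'edi theorem for commuting transformations}, J. Analyse Math. 34 (1978), 275--291.

\bibitem{FKW} {\sc H. Furstenberg, Y. Katznelson and B. Weiss}, {\em Ergodic theory and configurations in sets of positive density}, in Mathematics of Ramsey Theory, Springer, 1990, 184--198.

\bibitem{Gr} {\sc R. L. Graham}, {\em Recent trends in Euclidean Ramsey theory}, Discrete Math. 136 (1994), 119--127.

\bibitem{GT} {\sc B. Green and T. Tao}, {\em The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012), 465--540.

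\bibitem{GTZ} {\sc B. Green, T. Tao and T. Ziegler}, {\em An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012), 1231--1372.

\bibitem{JMR} {\sc J.-L. Joly, G. M\'etivier and J. Rauch}, {\em Trilinear compensated compactness and nonlinear geometric optics}, Ann. of Math. 142 (1995), 121--169.

\bibitem{K} {\sc V. Kova\v c}, {\em Density theorems for anisotropic point configurations}, arXiv:2008.01060.

\bibitem{KP} {\sc V. Kova\v c and B. Predojevi\'c}, {\em Large dilates of hypercube graphs in the plane}, Anal. Math. 50 (2024).

\bibitem{KS} {\sc V. Kova\v c and A. A. Santos Sep\v ci\'c}, {\em Near-optimal density theorems for large dilates of large point configurations}, arXiv:2604.18544.

\bibitem{KMPW} {\sc B. Krause, M. Mirek, S. Peluse and J. Wright}, {\em Polynomial progressions in topological fields}, Forum Math. Sigma 12 (2024).

\bibitem{La} {\sc S. Lang}, {\em Introduction to Complex Hyperbolic Spaces}, Springer, 1987.

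\bibitem{LM} {\sc N. Lyall and \'A. Magyar}, {\em Distance graphs and sets of positive upper density in $\R^d$}, Anal. PDE 13 (2020), 685--700.

\bibitem{LM2} {\sc N. Lyall and \'A. Magyar}, {\em Weak hypergraph regularity and applications to geometric Ramsey theory}, arXiv:2301.11319.

\bibitem{Sz} {\sc B. Szegedy}, {\em On higher order Fourier analysis}, arXiv:1203.2260.

\bibitem{TZ} {\sc T. Tao and T. Ziegler}, {\em Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors}, Discrete Anal. 2016, Paper No. 13.

\bibitem{Z} {\sc T. Ziegler}, {\em Nilfactors of $\R^m$-actions and configurations in sets of positive upper density in $\R^m$}, J. Anal. Math. 99 (2006), 249--266.

\end{thebibliography}
\end{document}
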